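\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{{\rm gap}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title[Log-concave exchange models]{Spectral gap of log-concave exchange models\\ on arbitrary graphs, and cutoff on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gibbs sampler for i.i.d.\ real spins conditioned on their sum, in which two spins at a time are resampled along the edges of a weighted graph. For every log-concave single-site density, every value of the sum and every graph, we show that the spectral gap is at least one third of the gap of a single random walk. The same holds for block updates, and on large tori the two gaps are asymptotically equal. We also prove total variation cutoff on tori of every dimension, uniformly over the single-site density. For general convex potentials, such results were known on the segment. The proof dominates the difference of two coupled samplers, in convex order, by a signed Kipnis--Marchioro--Presutti process. This lets us apply the hidden parameter method of Kim, Quattropani and Sau to models with no invariant spaces of higher-degree polynomials.
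\end{abstract}
\maketitle

\section{Introduction. From KMP to arbitrary convex potentials}

\subsection{The model}
Let $V$ be a set of $n\ge2$ sites, and let symmetric rates $c_{xy}\ge0$ make it a connected graph $G$. Fix an open interval $I\subseteq\R$, a convex function $\Phi:I\to\R$ such that $w=e^{-\Phi}\one_I$ is integrable, and $\rho\in I$. The state space and the equilibrium measure are
\[
\Omega=\Big\{\eta\in I^V:\sum_x\eta_x=n\rho\Big\},\qquad \mu(d\eta)\propto\prod_x w(\eta_x)\,d\eta .
\]
Each edge $\{x,y\}$ rings at rate $c_{xy}$. When it does, the pair $(\eta_x,\eta_y)$, with sum $s$, is replaced by $(X,s-X)$, where $X$ has density
\begin{equation}\label{eq:ps}
p_s(t)\propto w(t)\,w(s-t).
\end{equation}
We call this process the \emph{log-concave exchange model}. It is reversible for $\mu$.

For $w(t)=e^{-t}\one_{t>0}$, the ratio $X/s$ is uniform and we get the Kipnis--Marchioro--Presutti (KMP) model \cite{KMP}. For $w=\one_{(0,1)}$ we get a Gibbs sampler on a slice of the cube. On a segment, the partial sums of $\eta$ follow the heat-bath dynamics of a $\nabla\varphi$ interface with potential $\Phi$. On the complete graph, the model is one of the binary collision processes of \cite{Cap}.

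\subsubsection{The spectral gap problem}
Write $\gap$ for the $L^2(\mu)$ spectral gap of the model. Write $\lambda_1$ for that of the random walk with jump rates $c_{xy}/2$, whose generator we denote by $-\Delta$. Linear observables give $\gap\le\lambda_1$. The problem is to decide whether convexity of $\Phi$ alone implies a matching lower bound, uniformly in $G$ and $\rho$.

Two cases are well understood. The first is the segment with unit rates. There Caputo, Labb\'e and Lacoin \cite{CLL} proved, under mild assumptions on the convex potential, that $\gap=\lambda_1$ and that cutoff occurs at time $\log n/(2\lambda_1)$. Their proof uses the ordering of height functions, which is special to that geometry. The second is that of gamma densities, for which the generator preserves polynomials. Kim, Quattropani and Sau \cite{KQS} compared $\gap$ with $\lambda_1$ on every graph in this case. Caputo, Quattropani and Sau \cite{CQS} then showed, also for hypergraphs, that the gap is attained in degree at most two.

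Outside these cases the problem has, to our knowledge, remained open even on the complete graph. Caputo \cite{Cap} reduced the complete graph to a strict three-site inequality, which must hold uniformly in the conserved quantity. He verified it for solvable continuous models and their small perturbations. Sasada \cite{Sas} compared boxes in $\mathbb Z^d$ with the complete graph. Smith \cite{Smi13} treated the central slice of the cube on the complete graph.

General results on log-concave measures do not settle the question. The bounds for Gibbs samplers in \cite{ALZ} depend on a condition number. The Poincar\'e inequalities for $\mu$ in \cite{BM}, and those given by the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL}), involve the form $\mu(|\nabla f|^2)$. That form is unbounded on $L^2(\mu)$, so the heat-bath form cannot control it.

\subsubsection{Main result}
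Let $\Delta^{-1}$ be the inverse of $\Delta$ on $\one^\perp$, extended by zero on constants.

\begin{theorem}[Spectral gap]\label{th:gap}
For all $G$, $w$ and $\rho$ as above,
\begin{equation}\label{eq:main1}
\frac13\Big(1+\frac1n\Big)\lambda_1\le\gap\le\lambda_1 ,
\end{equation}
and
\begin{equation}\label{eq:main2}
\frac1{\lambda_1}\le\frac1{\gap}\le\frac1{\lambda_1}+3\max_x\Delta^{-1}(x,x).
\end{equation}
\end{theorem}

The bounds do not involve $w$ or $\rho$, and no smoothness or strict convexity is assumed. Log-concavity cannot be dropped (Section \ref{sec:examples}). We do not claim that the constant $1/3$ is optimal.

The second bound is often asymptotically exact. On the torus $(\mathbb Z/L\mathbb Z)^d$ with unit rates, $\lambda_1=1-\cos(2\pi/L)$, and
\begin{equation}\label{eq:green}
\Delta^{-1}(x,x)=O(L),\ O(\log L),\ O(1)\qquad\text{for } d=1,\ d=2,\ d\ge3 .
\end{equation}
Thus for $d\ge3$ the relaxation time is $L^2/(2\pi^2)+O(1)$, uniformly over all convex potentials and all densities.

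\subsection{Proof strategy and hidden parameter model}
The KMP model multiplies a row vector by random stochastic matrices. Its hidden parameter model, introduced in \cite{DFG} (see also \cite{GRT}), applies the same matrices to a column vector $\theta$. At an update, $\theta_x$ and $\theta_y$ both become $U\theta_x+(1-U)\theta_y$, with $U$ uniform. The idea of \cite{KQS} is to move the spectral problem to this process. Its equilibria are flat, and its spatial variance contracts on every graph by a second moment computation.

In \cite{KQS} the transfer goes through polynomial eigenfunctions, which are not available for general $w$. We transfer the difference of two configurations instead. Update $\eta$ and $\eta'$ with the same quantile $U$ of \eqref{eq:ps}. Then $v=\eta-\eta'$ changes by
\[
(v_x,v_y)\longmapsto\big(A\,(v_x+v_y),\,(1-A)(v_x+v_y)\big),
\]
where $A$ has mean $1/2$ and depends on both configurations. Efron's monotonicity theorem \cite{Efr} gives $0\le A\le1$, which is too weak here: it allows the discrepancy to jump around without ever spreading out. Our main new ingredient is the sharp bound
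\[
|A-\tfrac12|\le|U-\tfrac12| .
\]
It says that $v$ is dominated in convex order by a KMP model with signed masses, and that model has a hidden parameter process. We then pass from contraction to the spectral gap in the manner of Chen and Wang \cite{CW}, as was done for KMP in \cite{GKS,Hau}. This step loses a factor two with respect to \cite{KQS}. To obtain \eqref{eq:main2}, we replace the variance by a quadratic form built from the resolvent of $\Delta$.

\subsection{Mixing times and cutoff}
Let $|\cdot|$ and $|\cdot|_1$ be the Euclidean and $\ell^1$ norms on $\R^V$, and put $\sigma^2=\Var_\mu(\eta_x)$. Since $\Omega$ may be unbounded, the initial condition has to be restricted, as in \cite{CLL}. For $K\ge1$ and $\delta\in(0,1)$, let $\Omega_K=\{\eta\in\Omega:|\eta-\rho\one|^2\le Kn\sigma^2\}$ and
\[
t_{\rm mix}(\delta,K)=\inf\Big\{t:\sup_{\eta\in\Omega_K}\|\PP_\eta(\eta_t\in\cdot)-\mu\|_{\rm TV}\le\delta\Big\}.
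\]
If $I$ is bounded and $K\ge|I|^2/\sigma^2$, this is the worst-case mixing time.

\begin{theorem}[Mixing]\label{th:mix}
There is an absolute constant $C$ such that, for all $G,w,\rho,K,\delta$,
\[
t_{\rm mix}(\delta,K)\le C\lambda_1^{-1}\log(Kn/\delta).
\]
\end{theorem}

\begin{theorem}[Cutoff]\label{th:cutoff}
Fix $d\ge1$, $K\ge1$ and $\delta\in(0,1)$. Let $G=(\mathbb Z/L\mathbb Z)^d$ with unit rates, so that $n=L^d$. For $L\ge L_0(d,K,\delta)$ and all $w$ and $\rho$,
\[
\frac{\log n-C_\delta}{2\lambda_1}\le t_{\rm mix}(\delta,K)\le\frac{\log n+(2d+7)\log\log n}{2\lambda_1},
\]
where $C_\delta$ depends only on $\delta$.
\end{theorem}

The universality found in \cite{CLL} therefore holds for conservative spins in every dimension. For the exclusion process, cutoff on higher-dimensional tori was recently proved in \cite{HKS}.

\subsection{Organization of the paper}
Section \ref{sec:general} states the results for block updates. Section \ref{sec:prelim} develops the coupling and the comparison with KMP. Section \ref{sec:proof} proves the spectral gap bounds, and Section \ref{sec:mixing} proves Theorems \ref{th:mix} and \ref{th:cutoff}. Section \ref{sec:examples} discusses sharpness.

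\section{General setting and main results}\label{sec:general}

\subsection{Block exchange models}
Give each $B\subseteq V$ with $|B|\ge2$ a rate $c_B\ge0$, so that the resulting hypergraph is connected. Let $E_Bf(\eta)$ be the mean of $f$ after resampling $(\eta_x)_{x\in B}$, with its sum fixed, from the density proportional to $\prod_{x\in B}w(\eta_x)$. Log-concave laws have all moments, so this is defined at every $\eta\in\Omega$ when $f$ is Lipschitz. Each $E_B$ is an orthogonal projection in $L^2(\mu)$. Set
\[
\cL=\sum_Bc_B(E_B-{\rm Id}),\qquad \cS_t=e^{t\cL},\qquad \gap=\inf_{\Var_\mu(f)=1}\mu(-f\cL f).
\]

Let $Q_B$ be the orthogonal projection of $\R^V$ onto the zero-sum vectors supported in $B$. Let $\Pi=Q_V$ and $\Delta=\sum_Bc_BQ_B$, and let $\lambda_1>0$ be the smallest eigenvalue of $\Delta$ on $\one^\perp$. By exchangeability,
\begin{equation}\label{eq:linear}
\cL(\psi\cdot\eta)=-(\Delta\psi)\cdot\eta,\qquad \Var_\mu(\psi\cdot\eta)=\frac{n\sigma^2}{n-1}|\psi|^2\qquad(\psi\in\one^\perp).
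\end{equation}
In particular $\gap\le\lambda_1$. For $0\le\lambda<\lambda_1$, let $G_\lambda$ equal $(\Delta-\lambda)^{-1}$ on $\one^\perp$ and zero on constants. Then, as quadratic forms,
\begin{equation}\label{eq:resolvent}
0\le G_\lambda\le(1-\lambda/\lambda_1)^{-1}\Delta^{-1}.
\end{equation}

\subsection{The comparison process}
Let $D$ be uniformly distributed on the probability vectors supported in $B$. Let $R_B$ be the random matrix whose rows in $B$ all equal $D$ and whose other rows are those of the identity. Let $M_t=R_{B_1}\cdots R_{B_k}$, where $B_1,\dots,B_k$ are the blocks ringing in $[0,t]$ and each factor uses a fresh $D$. For a row vector $v$, the process $vM_t$ is the KMP model with signed masses.

A seminorm $N$ on $\R^V$ \emph{controls} $f:\Omega\to\R$ if $|f(\eta)-f(\eta')|\le N(\eta-\eta')$ for all $\eta,\eta'\in\Omega$.

\subsection{Main results}
\begin{theorem}[Domination by KMP]\label{th:dom}
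If $N$ controls $f$, then the seminorm $v\mapsto\E N(vM_t)$ controls $\cS_tf$.
\end{theorem}

\begin{theorem}[Spectral gap for blocks]\label{th:block}
Let $b=\min\{|B|:c_B>0\}$, and set
\[
\gamma=\frac b{b+1}\Big(1+\frac1n\Big),\qquad \Gamma=\max_{B:\,c_B>0}\ \sum_{x\in B}\Delta^{-1}(x,x).
\]
Then $\frac\gamma2\lambda_1\le\gap\le\lambda_1$ and $\gap^{-1}\le\lambda_1^{-1}+\frac32\Gamma$.
\end{theorem}

Theorem \ref{th:gap} is the case in which all blocks are pairs.

\section{Quantile coupling, convex order, and hidden parameters}\label{sec:prelim}

\subsection{Two spins}
For $s\in2I$, let $F_s$ be the distribution function of $p_s$, and let $X(s,u)=F_s^{-1}(u)$ for $u\in(0,1)$. The density $p_s$ is log-concave and symmetric about $s/2$. Hence
\begin{equation}\label{eq:sym}
X(s,1-u)=s-X(s,u).
\end{equation}

\begin{lemma}\label{lem:quantile}
For all $s,s'\in2I$ and $u\in(0,1)$,
\[
\Big|X(s,u)-X(s',u)-\frac{s-s'}2\Big|\le\Big|u-\frac12\Big|\,|s-s'| .
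\]
\end{lemma}

\begin{proof}
\emph{Step 1. Smooth potentials.} Assume $I=\R$, with $\Phi\in C^1$ and $\Phi'$ bounded. We may then differentiate under the integral sign, and $X$ is $C^1$. Fix $s$ and let $z=\int\Phi'(s-t)p_s(t)\,dt$, so that $\partial_s\log p_s(t)=z-\Phi'(s-t)$. Differentiating $F_s(X(s,u))=u$ gives
\[
p_s(X(s,u))\,\partial_sX(s,u)=h(u):=\int_0^u\big[\Phi'(s-X(s,r))-z\big]\,dr .
\]
The integrand is nonincreasing in $r$ and has total integral zero. So $h$ is concave, with $h(0)=h(1)=0$. By \eqref{eq:sym}, $h(1-u)=-\int_0^u[\Phi'(X(s,r))-z]\,dr$. Therefore
\[
h(u)+h(1-u)=\int_{-\infty}^{X(s,u)}\big[\Phi'(s-t)-\Phi'(t)\big]p_s(t)\,dt=p_s(X(s,u)),
\]
and
\[
\partial_sX(s,u)=\frac{h(u)}{h(u)+h(1-u)} .
\]
By concavity, $h(r)/r$ is nonincreasing and $h(r)/(1-r)$ is nondecreasing. For $u\le1/2$ this gives
\[
(1-u)h(u)\ge u\,h(1-u),\qquad(1-u)h(1-u)\ge u\,h(u),
\]
that is, $u\le\partial_sX(s,u)\le1-u$. With \eqref{eq:sym}, we get $|\partial_sX-\frac12|\le|u-\frac12|$ for all $u$. Integrating in $s$ proves the claim.

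\emph{Step 2. General potentials.} Convexity and integrability give $\Phi(t)\ge\alpha|t|-\beta$ on $I$, for some $\alpha>0$ and $\beta$. For $j\ge\alpha$, let $\Phi_j$ be the moving average, over a centered window of length $j^{-2}$, of
\[
t\longmapsto\inf_{y\in I}\{\Phi(y)+j|t-y|\}.
\]
Then $\Phi_j$ is as in Step 1, and $\Phi_j(t)\ge\alpha|t|-\beta$ on $\R$. Also $e^{-\Phi_j}\to w$ off $\partial I$. By dominated convergence, the corresponding densities converge to $p_s$ in $L^1$. The quantiles converge too, since $p_s$ is positive inside its support. The inequality passes to the limit.
\end{proof}

The next lemma is used only for total variation. It relies on two standard facts \cite[Lemmas 5.4 and 5.5]{LV}. A log-concave probability density on $\R$ with variance $\tau^2$ is bounded by $1/\tau$, and it gives mass at least $1/e$ to each side of its mean. Put $m(s)=\max p_s=p_s(s/2)$.

\begin{lemma}\label{lem:aux}
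For $s,s'\in2I$, $\frac14\le u\le u'\le\frac34$ and $x\ne y$:
\begin{enumerate}
\item[(a)] $\|p_s-p_{s'}\|_{\rm TV}\le|s-s'|\min\{m(s),m(s')\}$;
\item[(b)] $u'-u\le m(s)\,[X(s,u')-X(s,u)]\le2(u'-u)$;
\item[(c)] $\mu(m(\eta_x+\eta_y))\le\sqrt2/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\ell=s-s'>0$. The ratio $p_s/p_{s'}$, with values in $[0,\infty]$, is nondecreasing on the union of the supports. So the distance equals $\sup_t(F_{s'}-F_s)(t)$. Lemma \ref{lem:quantile} gives $X(s,u)\le X(s',u)+\ell$, that is, $F_{s'}(t)\le F_s(t+\ell)$ for all $t$. The supremum is therefore at most $\ell m(s)$ and at most $\ell m(s')$.

(b) The function $1/\partial_uX(s,u)=p_s(X(s,u))$ has right derivative $(\log p_s)'(X(s,u))$, so it is concave. It is nonnegative and has maximum $m(s)$ at $u=1/2$. Hence it lies in $[m(s)/2,m(s)]$ on $[1/4,3/4]$.

(c) By Pr\'ekopa's theorem, $(\eta_x-\eta_y)/2$ has a log-concave density under $\mu$. Its value at zero is $\mu(m(\eta_x+\eta_y))$. Its variance is at least $\sigma^2/2$ by \eqref{eq:linear}.
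\end{proof}

\subsection{One update}
For a seminorm $N$, define the seminorm $\cK_BN(v)=\E N(vR_B)$.

\begin{proposition}\label{pr:one}
If $N$ controls $f$, then $\cK_BN$ controls $E_Bf$.
\end{proposition}

\begin{proof}
\emph{Step 1. Pairs.} Let $B=\{x,y\}$ and $v=\eta-\eta'$, and let $s,s'$ be the sums of $\eta,\eta'$ over $B$. For $a\in\R$, let $\varphi(a)$ be the value of $N$ on the vector obtained from $v$ by replacing $(v_x,v_y)$ with $(s-s')(a,1-a)$. Then $\varphi$ is convex and $\cK_BN(v)=\int_0^1\varphi$.

Let $A(u)=(X(s,u)-X(s',u))/(s-s')$, with $A=1/2$ if $s=s'$. Updating both configurations with the same quantile gives
\[
|E_Bf(\eta)-E_Bf(\eta')|\le\int_0^1\varphi(A(u))\,du .
\]
We have $A(1-u)=1-A(u)$ by \eqref{eq:sym}, and $|A(u)-\frac12|\le|u-\frac12|$ by Lemma \ref{lem:quantile}. Convexity gives
\[
\varphi(A(u))+\varphi(A(1-u))\le\varphi(u)+\varphi(1-u).
\]
Integrating over $u\in(0,1/2)$ finishes this case.

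\emph{Step 2. Larger blocks.} Let $j=|B|$. Let $P$ and $\cK$ be the averages of $E_e$ and of $\cK_e$ over the pairs $e\subset B$. By Step 1, $\cK^kN$ controls $P^kf$. It suffices to show that $P^kf\to E_Bf$ and $\cK^kN\to\cK_BN$ pointwise.

For $e=\{x,y\}$,
\[
\E|vR_e|^2=|v|^2-\tfrac12(v_x-v_y)^2+\tfrac16(v_x+v_y)^2 .
\]
Suppose $v$ is in the range of $Q_B$. Then so is $vR_e$, and the average of the right-hand side over $e\subset B$ is $\big(1-\frac{2(j+1)}{3j(j-1)}\big)|v|^2$. Hence $\cK^kN(v)\le\epsilon_k|v|$ on that range, for some $\epsilon_k\to0$.

Now let $\tilde\eta$ be obtained from $\eta$ by resampling $B$. Since $E_BP^kf=E_Bf$,
\[
|P^kf(\eta)-E_Bf(\eta)|\le\E|P^kf(\eta)-P^kf(\tilde\eta)|\le\epsilon_k\,\E|\eta-\tilde\eta|\to0 .
\]
Similarly, the law of $D$ is invariant under KMP pair updates in $B$, so $\cK_B\cK^kN=\cK_BN$. For every $v\in\R^V$ this gives
\[
|\cK^kN(v)-\cK_BN(v)|\le\E\,\cK^kN(v-vR_B)\le\epsilon_k\,\E|v-vR_B|\to0.\qedhere
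\]
\end{proof}

\subsection{The hidden parameter model}
This is the Markov process on column vectors $\theta\in\R^V$ with generator
\[
\mathscr Lg(\theta)=\sum_Bc_B\big(\E g(R_B\theta)-g(\theta)\big).
\]
Given their number, the factors of $M_t$ are i.i.d., so their order can be reversed. Thus $M_t\theta$ has the law at time $t$ of this process started from $\theta$.

The vector $D$ has mean $\one_B/|B|$ and covariance $Q_B/(|B|(|B|+1))$. Moreover,
\[
R_B\theta=\theta-Q_B\theta+\big[(D-\E D)\cdot\theta\big]\one_B .
\]
For a symmetric matrix $H$ and $g_H(\theta)=\theta\cdot H\theta$, it follows that
\begin{equation}\label{eq:hidden}
\mathscr Lg_H(\theta)=-2\,\theta\cdot H\Delta\theta+\sum_Bc_B\Big[g_H(Q_B\theta)+\frac{g_H(\one_B)\,|Q_B\theta|^2}{|B|(|B|+1)}\Big].
\end{equation}

\section{Proofs of main results}\label{sec:proof}

\subsection{Contraction of the hidden parameter model}
Case (i) below is the variance estimate of \cite{KQS}, in the block form of \cite{CQS}. Case (ii) is the resolvent refinement.

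\begin{lemma}\label{lem:contraction}
We have $\mathscr Lg_H\le-2\lambda g_H$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\lambda=\gamma\lambda_1/2$ and $H=\Pi$;
\item[(ii)] $\lambda^{-1}=\lambda_1^{-1}+\frac32\Gamma$ and $H=\Pi+\lambda G_\lambda$.
\end{enumerate}
In both cases, for all $v\in\one^\perp$ and $t\ge0$,
\begin{equation}\label{eq:decay}
\E|vM_t|^2\le\tr(H)\,e^{-2\lambda t}|v|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\theta\cdot\Delta\theta=\sum_Bc_B|Q_B\theta|^2$. In case (i), $g_\Pi(\one_B)=|B|(1-|B|/n)$, so \eqref{eq:hidden} becomes
\[
\mathscr Lg_\Pi(\theta)=-\Big(1+\frac1n\Big)\sum_Bc_B\frac{|B|}{|B|+1}|Q_B\theta|^2\le-\gamma\lambda_1g_\Pi(\theta).
\]

In case (ii), $H\Delta=\Delta+\lambda H$. The summand $\Pi$ of $H$ contributes at most $\frac43|Q_B\theta|^2$ to the bracket in \eqref{eq:hidden}. The vectors $Q_B\theta$ and $\one_B$ are orthogonal and supported in $B$, and $G_\lambda\ge0$. By \eqref{eq:resolvent}, the summand $\lambda G_\lambda$ therefore contributes at most
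\[
\lambda\,|Q_B\theta|^2\sum_{x\in B}G_\lambda(x,x)\le\frac{\lambda\Gamma}{1-\lambda/\lambda_1}|Q_B\theta|^2=\frac23|Q_B\theta|^2 .
\]
So the sum over $B$ in \eqref{eq:hidden} is at most $2\,\theta\cdot\Delta\theta$, and $\mathscr Lg_H\le-2\lambda g_H$.

Finally, $H\ge\Pi$ in both cases. For $v\in\one^\perp$ this gives $(v\cdot\theta)^2\le|v|^2g_H(\theta)$. By Gr\"onwall's inequality,
\[
\E|vM_t|^2=\sum_x\E(v\cdot M_t\one_x)^2\le|v|^2e^{-2\lambda t}\sum_xg_H(\one_x).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:dom}}
The function $\cS_tf$ is the average of $E_{B_1}\cdots E_{B_k}f$ over the sequence of blocks ringing in $[0,t]$. By Proposition \ref{pr:one}, each such function is controlled by
\[
\cK_{B_1}\cdots\cK_{B_k}N(v)=\E N(vR_{B_1}\cdots R_{B_k}).
\]
Averaging over the sequence proves the theorem.\qed

\subsection{Proof of Theorem \ref{th:block}}
The bound $\gap\le\lambda_1$ follows from \eqref{eq:linear}. Take $(\lambda,H)$ from either case of Lemma \ref{lem:contraction}, and let $f$ be bounded and $1$-Lipschitz. By Theorem \ref{th:dom}, Jensen's inequality and \eqref{eq:decay},
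\[
\Var_\mu(\cS_tf)\le\frac12\iint\E|(\eta-\eta')M_t|^2\,\mu(d\eta)\mu(d\eta')\le n\sigma^2\,\tr(H)\,e^{-2\lambda t}.
\]
The left-hand side equals $\int e^{-2rt}\,\nu_f(dr)$, where $\nu_f$ is the spectral measure of $-\cL$ at $f-\mu(f)$. Letting $t\to\infty$ shows that $\nu_f([0,\lambda))=0$. Bounded Lipschitz functions are dense in $L^2(\mu)$. Hence the spectral projection of $[0,\lambda)$ vanishes on all mean-zero functions, and $\gap\ge\lambda$.\qed

\section{Mixing times. Proofs of Theorems \ref{th:mix} and \ref{th:cutoff}}\label{sec:mixing}

In this section all blocks are pairs. Rescaling the spins, we assume $\sigma=1$.

\subsection{Exact coupling}
Fix a site $o$, infect it at time zero, and let the infection cross each edge when it rings. Let $\tau$ be the time at which all sites are infected. The next lemma looks at the future of the clocks in order to merge two nearby configurations, a device used by Smith \cite{Smi14} on the simplex.

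\begin{lemma}\label{lem:merge}
Let $(\eta,\eta')$ be a random pair in $\Omega^2$ with $\eta'\sim\mu$. Let $(\eta_t)$ be the model started from $\eta$. For all $\ell,T>0$,
\[
\|\PP(\eta_T\in\cdot)-\mu\|_{\rm TV}\le\PP(|\eta-\eta'|_1>\ell)+\PP(\tau>T)+\sqrt2\,n\ell .
\]
\end{lemma}

\begin{proof}
Use the same clocks on $[0,T]$ for both copies, and condition on them. Let $\Lambda_t$ be the set of sites from which $o$ can be reached along edges ringing at increasing times in $(t,T]$. Then $\Lambda_T=\{o\}$, and $\PP(\Lambda_0\ne V)=\PP(\tau>T)$ by time reversal. Assume that $\Lambda_0=V$ and $|\eta-\eta'|_1\le\ell$. We aim to keep $\eta_t-\eta'_t$ supported in $\Lambda_t$, with $\ell^1$ norm at most $\ell$.

Suppose an edge rings at time $t$ with both or neither of its endpoints in $\Lambda_t$. Then $\Lambda_{t-}=\Lambda_t$, and we use the same quantile in both copies. Both properties are preserved, since $0\le A\le1$.

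Otherwise the edge is $\{x,y\}$ with $y\in\Lambda_t$ and $\Lambda_{t-}=\Lambda_t\cup\{x\}$. This happens $n-1$ times. We couple the new spins at $x$ maximally. On success the discrepancy at $x$ moves to $y$, and both properties are preserved. Given the clocks, the second copy has law $\mu$ before each update. By Lemma \ref{lem:aux}(a) and (c), the first failure occurs at a given one of these updates with probability at most $\sqrt2\,\ell$.

If there is no failure, $\eta_T-\eta'_T$ is supported at $o$ and has sum zero. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mix}]
Start from $\theta_0=\one_o$, and replace $\theta_x,\theta_y$ by their mean whenever $\{x,y\}$ rings. As in \cite{AL}, $|\Pi\theta|^2$ has drift $-\theta\cdot\Delta\theta$, so $\E|\Pi\theta_T|^2\le e^{-\lambda_1T}$. If $\tau>T$, some coordinate of $\theta_T$ is zero, and then $|\Pi\theta_T|^2\ge n^{-2}$. Hence $\PP(\tau>T)\le n^2e^{-\lambda_1T}$.

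Let $\eta\in\Omega_K$, so that $\int|\eta-\eta'|^2\mu(d\eta')\le2Kn$. Apply Theorem \ref{th:dom} with $N=|\cdot|_1$, then \eqref{eq:decay} in case (i). By Kantorovich duality, $\eta_t$ can be coupled with some $\eta'\sim\mu$ so that
\[
\E|\eta_t-\eta'|_1\le\sqrt{2K}\,n^{3/2}e^{-\lambda_1t/3}.
\]
Apply Lemma \ref{lem:merge} to this pair, with
\[
\ell=\frac{\delta}{6n},\qquad T=\frac1{\lambda_1}\log\frac{3n^2}\delta,\qquad t=\frac3{\lambda_1}\log\frac{18\sqrt{2K}\,n^{5/2}}{\delta^2}.
\]
Each of the three error terms is at most $\delta/3$, so $t_{\rm mix}(\delta,K)\le t+T$.
\end{proof}

\subsection{A Lyapunov function on the torus}
For the rest of the section, $G$ is the torus and $L$ is large. Implicit constants depend only on $d$ and $K$. The eigenvalues of $\Delta$ are $\sum_i(1-\cos(2\pi k_i/L))$, for integer vectors $k\in(-L/2,L/2]^d$. They lie between $8|k|^2/L^2$ and $2d$, which gives \eqref{eq:green}.

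The factor $\tr(H)$ in \eqref{eq:decay} is too large for cutoff. We avoid it by applying the resolvent directly to the discrepancy.

Run a copy $\eta_t$ from $\eta\in\Omega_K$ and a copy $\eta'_t$ from $\mu$, with the same clocks and quantiles. Let $v=\eta'-\eta$. Orient each edge $e=(x,y)$ in the positive coordinate direction and put $a_e=\one_x-\one_y$, so that $\Delta=\frac12\sum_ea_ea_e^{T}$. When $e$ rings, $v$ jumps by $\xi_ea_e$ for a random scalar $\xi_e$. Given the past, Lemma \ref{lem:quantile} yields
\[
\E\xi_e=-\tfrac12\,a_e\cdot v,\qquad \E\xi_e^2\le\tfrac14(v_x-v_y)^2+\tfrac1{12}(v_x+v_y)^2 .
\]
Summing over edges,
\begin{equation}\label{eq:xi}
\sum_e\E\xi_e^2\le\tfrac13\big(v\cdot\Delta v+d|v|^2\big)\le d|v|^2 .
\end{equation}
Here and below the jump rates are bounded, and a jump multiplies $|v|$ by a bounded factor. So Dynkin's formula applies to quadratic functions of $v$.

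Put
\[
\lambda_*=\Big(1-\frac1{\log n}\Big)\lambda_1,\qquad W_\lambda=G_\lambda+\frac\Pi d,\qquad q_\lambda(v)=v\cdot W_\lambda v .
\]
By symmetry, $r_\lambda=q_\lambda(a_e)$ does not depend on $e$.

\begin{lemma}\label{lem:lyap}
We have $r_0\le4$. For $\lambda\in\{0,\lambda_*\}$, the drift of $q_\lambda(v)$ is at most $-2\lambda q_\lambda(v)-\frac14|v|^2$.
\end{lemma}

\begin{proof}
Averaging over the $nd$ edges gives
\[
r_\lambda=\frac2{nd}\tr(\Delta W_\lambda)\le\frac4d+\frac{2\lambda}{nd}\tr(G_\lambda).
\]
By \eqref{eq:resolvent} and \eqref{eq:green}, the last term is $O(L^{-1}\log n)$. Hence $r_0\le4$ and $r_\lambda\le9/(2d)$. The drift equals $-2\,v\cdot\Delta W_\lambda v+r_\lambda\sum_e\E\xi_e^2$. By \eqref{eq:xi}, this is at most
\[
-2|v|^2-2\lambda\,v\cdot G_\lambda v-\frac2d\,v\cdot\Delta v+\frac3{2d}\,v\cdot\Delta v+\frac32|v|^2
\le-2\lambda q_\lambda(v)-\Big(\frac12-\frac{2\lambda}d\Big)|v|^2 .
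\]
The claim follows because $\lambda_1\to0$.
\end{proof}

Since $\E|v_0|^2\le2Kn$ and $W_{\lambda_*}\le2\lambda_1^{-1}\log n$, the lemma gives
\begin{equation}\label{eq:energy}
e^{2\lambda_*t}\,\E q_{\lambda_*}(v_t)+\frac14\int_0^te^{2\lambda_*s}\,\E|v_s|^2\,ds\le\frac{4Kn\log n}{\lambda_1}.
\end{equation}

\subsection{Proof of the lower bound in Theorem \ref{th:cutoff}}
We follow Wilson's method \cite{Wil}, applied to the discrepancy. Let $\psi_x=\cos(2\pi x_1/L)$. The one-site marginal of $\mu$ is log-concave with mean $\rho$ and variance one. By the facts recalled before Lemma \ref{lem:aux}, $I$ contains $(\rho-1/e,\rho+1/e)$. So we may start from $\eta=\rho\one+\psi/3\in\Omega_K$.

The process $Z_t=-e^{\lambda_1t}\,\psi\cdot v_t$ is a martingale with mean $n/6$, and $\Var(Z_0)\le n$ by \eqref{eq:linear}. Also $(\psi\cdot a_e)^2\le5\lambda_1$. For $t\le\log n/(2\lambda_1)$, the bounds \eqref{eq:xi} and \eqref{eq:energy} give
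\[
\Var(Z_t)\le n+5d\lambda_1\int_0^te^{2\lambda_1s}\,\E|v_s|^2\,ds=O(n\log n).
\]
Thus $Z_t\ge n/7$ with probability $1-o(1)$.

Take $t=(\log n-2z)/(2\lambda_1)$ with $z>0$ fixed. Then $\psi\cdot\eta_t=\psi\cdot\eta'_t+e^zZ_t/\sqrt n$, and $\psi\cdot\eta'_t$ is centered with variance at most $n$. By Chebyshev's inequality, the set $\{\psi\cdot\eta\ge e^z\sqrt n/14\}$ has $\mu$-measure at most $196e^{-2z}$. It contains $\eta_t$ with probability at least $1-196e^{-2z}-o(1)$. Choosing $z$ with $392e^{-2z}<1-\delta$ completes the proof.\qed

\subsection{Proof of the upper bound in Theorem \ref{th:cutoff}}
Near the cutoff time, the discrepancy is still far too large for Lemma \ref{lem:merge}. We speed up its decay by slightly biasing the quantiles of the stationary copy, at a vanishing cost in entropy. This adapts the asymptotic couplings used for stochastic PDEs \cite{Hai,Mat}. Write $q=q_0$.

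\smallskip\noindent
\emph{Step 1. Free contraction.} Let $t_1=(\log n+(2d+6)\log\log n)/(2\lambda_1)$. Then $2\lambda_*t_1\ge2\lambda_1t_1-2$. Since $q\le q_{\lambda_*}$, the bound \eqref{eq:energy} gives
\begin{equation}\label{eq:t1}
\lambda_1\,\E q(v_{t_1})=O\big((\log n)^{-2d-5}\big).
\end{equation}

\smallskip\noindent
\emph{Step 2. The biased coupling.} Set
\[
t_2=t_1+\lambda_1^{-1},\qquad\kappa=\lambda_1(\log n)^2,\qquad m_*=(\log n)^{d+1},\qquad g_e=a_e\cdot W_0v .
\]
For $e=(x,y)$, let $s'_e=\eta'_x+\eta'_y$. Call $e$ \emph{good} if $m(s'_e)\le m_*$, and \emph{bad} otherwise. Call it \emph{active} if it is good and $q(v)\le1/\lambda_1$. When an active edge rings during $(t_1,t_2]$, the first copy uses the uniform quantile $U$ and the second uses
\[
\tilde U=U+\varepsilon_e\chi(U),\qquad\varepsilon_e=-\kappa\,m(s'_e)\,g_e,\qquad\chi(u)=\big(\tfrac14-|u-\tfrac12|\big)_+ .
\]
All other updates are as before. In particular, the law of the first copy is unchanged.

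By Cauchy--Schwarz, $g_e^2\le r_0q(v)$. So $|\varepsilon_e|\le2\kappa m_*\lambda_1^{-1/2}\le\frac12$ on active edges. The map $U\mapsto\tilde U$ is then an increasing bijection of $(0,1)$ that preserves $[1/4,3/4]$. By Lemma \ref{lem:aux}(b), the jump $\xi_e$ becomes $\xi_e-\kappa g_eY$, where $\chi(U)\le Y\le2\chi(U)$. Thus $\E Y\ge1/16$ and $0\le Y\le1/2$. Each active edge adds to the drift of $q(v)$ at most
\[
-\frac\kappa8g_e^2+4\kappa|g_e|\,\E|\xi_e|+\kappa^2g_e^2\le-\frac\kappa{16}g_e^2+128\kappa\,\E\xi_e^2 .
\]
We used $4|g\xi|\le g^2/32+128\xi^2$ and $\kappa\le1/32$. By Lemma \ref{lem:lyap}, \eqref{eq:xi} and $\kappa\to0$, the total drift of $q(v)$ is at most
\begin{equation}\label{eq:drift}
-\frac18|v|^2-\frac\kappa{16}\sum_{e\ \rm active}g_e^2 .
\end{equation}

\smallskip\noindent
\emph{Step 3. The cost of the bias.} Given the past, the relative entropy of $\tilde U$ with respect to the uniform law is $-\frac14\log(1-\varepsilon_e^2)\le\varepsilon_e^2$. By the chain rule, the path $(\eta'_t)_{t\le t_2}$ has relative entropy with respect to the stationary path at most
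\[
\kappa^2m_*^2\,\E\int_{t_1}^{t_2}\sum_{e\ \rm active}g_e^2\,dt\le16\kappa m_*^2\,\E q(v_{t_1})=O(1/\log n).
\]
Here we used \eqref{eq:drift} and then \eqref{eq:t1}. By Pinsker's inequality, the two path laws are within $o(1)$ in total variation.

\smallskip\noindent
\emph{Step 4. Fast contraction.} Let $n_\kappa=O((\log n)^d)$ be the number of characters of the torus with $\Delta$-eigenvalue at most $\kappa$. Call a time \emph{favorable} if $q(v)\le1/\lambda_1$ and there are at most $n/(4n_\kappa)$ bad edges. We claim that at such a time
\begin{equation}\label{eq:uncertainty}
q(v)\le\sum_{e\ \rm active}g_e^2+\frac{36}\kappa|v|^2 .
\end{equation}

To see this, split $v$ into its components with eigenvalues at most $\kappa$ and above $\kappa$. Split $g=g^-+g^+$ accordingly. We have $\sum_eg_e^2=2\,v\cdot W_0\Delta W_0v$, and $1\le\Delta W_0\le3$ on $\one^\perp$. Hence
\[
\sum_eg_e^2\ge2q(v),\qquad\sum_e(g_e^-)^2\le\sum_eg_e^2,\qquad\sum_e(g_e^+)^2\le\frac{18}\kappa|v|^2 .
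\]
On the edges of a fixed direction, $g^-$ is a combination of $n_\kappa$ characters. So $\max_e(g_e^-)^2\le(n_\kappa/n)\sum_e(g_e^-)^2$. It follows that
\[
\sum_{e\ \rm bad}g_e^2\le2\sum_{e\ \rm bad}(g_e^-)^2+2\sum_e(g_e^+)^2\le\frac12\sum_eg_e^2+\frac{36}\kappa|v|^2 ,
\]
which proves \eqref{eq:uncertainty}.

By \eqref{eq:drift} and \eqref{eq:uncertainty}, the drift of $q(v)$ is always nonpositive, and it is at most $-\kappa q(v)/288$ at favorable times. Let $T_t$ be the amount of favorable time in $[t_1,t]$. Then $e^{\kappa T_t/288}q(v_t)$ is a nonnegative supermartingale. By \eqref{eq:t1} and the maximal inequality, it stays below $1/\lambda_1$ on $[t_1,t_2]$ with probability $1-o(1)$. On this event $q(v_t)\le1/\lambda_1$ throughout.

Under $\mu$, the expected number of bad edges is at most $\sqrt2\,dn/m_*$, by Lemma \ref{lem:aux}(c). That number exceeds $n/(4n_\kappa)$ with probability $O(1/\log n)$. By Markov's inequality and Step 3, we get $T_{t_2}\ge1/(2\lambda_1)$ with probability $1-o(1)$. Therefore, with probability $1-o(1)$,
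\[
|v_{t_2}|_1^2\le nd\,q(v_{t_2})\le nd\,\lambda_1^{-1}e^{-(\log n)^2/576}\le n^{-4}.
\]

\smallskip\noindent
\emph{Step 5. Conclusion.} By Step 3, we can modify $\eta'_{t_2}$ on an event of probability $o(1)$ so that it has law $\mu$. Apply Lemma \ref{lem:merge} at time $t_2$, with $\ell=n^{-2}$ and $T=L^2$. Every site is joined to $o$ by a path of at most $dL$ edges. An exponential Markov inequality along these paths gives $\PP(\tau>L^2)\le n2^{dL}e^{-L^2/2}=o(1)$. So the distance to equilibrium is $o(1)$ at time $t_2+L^2=t_1+O(\lambda_1^{-1})$. All the estimates are uniform in $w$, $\rho$ and $\eta\in\Omega_K$.\qed

\section{Examples and sharpness}\label{sec:examples}

\subsection{The complete graph}
With unit rates, $\lambda_1=n/2$. Theorem \ref{th:gap} becomes an inequality of Efron--Stein type, valid for every log-concave $w$ and every $\rho$:
\[
\Var_\mu(f)\le\frac6{n+1}\sum_{\{x,y\}}\mu\big(\Var_\mu(f\mid\eta_z,\ z\ne x,y)\big).
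\]
For $w(t)=t^{\alpha-1}e^{-t}\one_{t>0}$, one has $\gap/\lambda_1=(2\alpha+2/n)/(2\alpha+1)$; see \cite[Section 5.1]{KQS}. Taking $\alpha=1$ shows that the best universal constant in \eqref{eq:main1} lies between $1/3$ and $2/3$. Letting $\alpha\to0$ and $n\to\infty$ shows that no such constant exists without log-concavity.

\subsection{Intervals of a segment}
Suppose $V=\{1,\dots,n\}$ and every block of positive rate is an interval. Then $\gap=\lambda_1$ for all rates and all log-concave $w$, which extends the identity of \cite{CLL}. Indeed, describe $v\in\one^\perp$ by its partial sums. In these coordinates each $R_B$ acts by a nonnegative matrix, and hence so does $M_t$. The mean of the latter matrix is similar to the restriction of $e^{-t\Delta}$ to $\one^\perp$. Thus $\E|vM_t|\le Ce^{-\lambda_1t}|v|$ with $C$ independent of $t$, and the proof of Theorem \ref{th:block} gives $\gap\ge\lambda_1$.

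\subsection{KMP is not the slowest model}
Theorem \ref{th:dom} cannot be upgraded to a direct comparison of gaps. Take the triangle with unit rates, on which the KMP gap is $4/3$, and let $w(t)=e^{-|t|}$ and $\rho=0$.

Put $S=|\eta|^2$. Under $\mu$, the norm $|\eta|_1$ is ${\rm Gamma}(2)$ distributed and independent of $\eta/|\eta|_1$. Hence $k:=\mu(S^2)/\mu(S)^2\ge120/36=10/3$. On $\Omega$ we have $\sum_x\eta_x^4=S^2/2$. Moreover, $\Var_\mu(S)=\sum_x{\rm Cov}_\mu(\mu(S\mid\eta_x),\eta_x^2)$. Cauchy--Schwarz now gives
\[
\frac{\sum_x\Var_\mu(\mu(S\mid\eta_x))}{\Var_\mu(S)}\ge\frac{\Var_\mu(S)}{3\Var_\mu(\eta_1^2)}=\frac{k-1}{k/2-1/3}\ge\frac74 .
\]
Using $S$ as a test function, we obtain $\gap\le3-7/4=5/4<4/3$.

\end{document}
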